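\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[No S.C.\ Spectrum for Quasi-Periodic CMV Matrices]{Absence of Singular Continuous Spectrum for CMV Matrices With Analytic Quasi-Periodic Verblunsky Coefficients}
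\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every analytic one-frequency sampling function, almost every frequency and almost every phase, we show that the standard CMV matrix has no singular continuous spectrum. Its spectral measure is absolutely continuous where the Lyapunov exponent vanishes and pure point elsewhere. The first half of this statement holds for every irrational frequency and includes the critical regime. The main tool applies to arbitrary ergodic Verblunsky coefficients. It also shows that almost surely, for all boundary conditions at once, the singular part of the spectral measure has Hausdorff dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the Lebesgue decomposition of measures on the unit circle whose Verblunsky coefficients are quasi-periodic or, more generally, ergodic. Our conventions are those of \cite{S1,S2}.

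A probability measure $\mu$ on $\partial\D$ with infinite support has orthonormal polynomials $\varphi_n$. Together with $\varphi_n^*(z)=z^n\overline{\varphi_n(1/\bar z)}$ they satisfy
$$
\rho_n\varphi_{n+1}(z)=z\varphi_n(z)-\bar\alpha_n\varphi_n^*(z),\qquad \rho_n=(1-|\alpha_n|^2)^{1/2}.
$$
The Verblunsky coefficients $\alpha_n\in\D$, $n\ge0$, determine $\mu$ and can be prescribed freely. They define a unitary five-diagonal operator on $\ell^2(\Z_+)$, the \emph{standard CMV matrix}, whose spectral measure is $\mu$. A two-sided sequence defines an \emph{extended CMV matrix} on $\ell^2(\Z)$.

Simon \cite[Notes to Section 10.16]{S2} asked for the spectral type when the coefficients are quasi-periodic. Wang and Damanik \cite{WD} proved localization for almost every frequency where the Lyapunov exponent is positive. Li, Damanik and Zhou \cite{LDZ} proved absolute continuity for small coefficients and Diophantine frequencies. They also pointed out that extended analytic quasi-periodic CMV matrices can be singular continuous, and they posed the problem of proving such a result for standard ones \cite[Remark C.3(b)]{LDZ}. We show that for almost every frequency and phase there is no such result, whatever the sampling function.

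Here is the setting. Let $T$ be an invertible ergodic transformation of a standard probability space $(\Omega,\PP)$, and let
\begin{equation}\label{erg}
\alpha_n(x)=\alpha(T^nx),\qquad \alpha:\Omega\to\D\ \text{measurable},\qquad \int\log(1-|\alpha|)\,d\PP>-\infty .
\end{equation}
For $\lambda\in\partial\D$, let $\mu_{x,\lambda}$ be the measure with coefficients $\{\lambda\alpha_n(x)\}_{n\ge0}$, and put $\mu_x=\mu_{x,1}$. The Aleksandrov parameter $\lambda$ plays the role of a boundary condition. For $\beta\in\D$, let $\cE_{x,\beta}$ be the extended CMV matrix obtained from $\{\alpha_n(x)\}_{n\in\Z}$ by replacing $\alpha_0(x)$ with $\beta$. Let $L(z)$ be the Lyapunov exponent of the Szeg\H{o} cocycle
\begin{equation}\label{coc}
A_z(x)=\frac1{\sqrt{1-|\alpha(x)|^2}}\begin{pmatrix}1&-\overline{\alpha(x)}\\-\alpha(x)&1\end{pmatrix}\begin{pmatrix}z^{1/2}&0\\0&z^{-1/2}\end{pmatrix},
\end{equation}
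and let $\cZ=\{\zeta\in\partial\D:L(\zeta)=0\}$. We say that an operator has \emph{no singular continuous spectrum in} a Borel set if the singular continuous parts of all its spectral measures vanish on that set.

Our main result concerns the analytic quasi-periodic case.

\begin{Theorem}\label{main}
Let $\alpha:\T\to\D$ be real-analytic, let $\omega$ be irrational, and let $Tx=x+\omega$ on $\T=\R/\Z$. Then for almost every $x\in\T$ the following hold.
\begin{itemize}
\item[(a)] The restriction of $\mu_x$ to $\cZ$ is purely absolutely continuous.
\item[(b)] For every $\lambda\in\partial\D$, the singular continuous part of $\mu_{x,\lambda}$ vanishes on $\cZ$.
\item[(c)] For every $\beta\in\D\setminus\{\alpha_0(x)\}$, $\cE_{x,\beta}$ has no singular continuous spectrum in $\cZ$.
\end{itemize}
\end{Theorem}

There is no smallness, genericity or arithmetic hypothesis. Combined with \cite{WD}, the theorem determines the spectral type.

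\begin{Corollary}\label{dich}
Let $\alpha:\T\to\D$ be real-analytic. For almost every $(\omega,x)$, the measure $\mu_x$ has no singular continuous part. It is absolutely continuous on $\cZ$ and pure point on $\partial\D\setminus\cZ$.
\end{Corollary}

Behind Theorem~\ref{main} is a result on all ergodic families. Define
$$
\cD=\Big\{\zeta\in\partial\D:\ \limsup_{t\downarrow0}\frac{L(e^{-2t}\zeta)}{L(e^{-t}\zeta)}>1\Big\}.
$$
This is a subset of $\cZ$, and $\cZ\setminus\cD$ has Hausdorff dimension zero. The two sets coincide if the density of states is H\"older continuous (Lemma~\ref{setD}), and also in the setting of Theorem~\ref{main} (Theorem~\ref{doubling}).

\begin{Theorem}\label{general}
In the setting \eqref{erg}, the following hold for almost every $x$.
\begin{itemize}
\item[(a)] For every $\lambda\in\partial\D$, the singular continuous part of $\mu_{x,\lambda}$ vanishes on $\cD$.
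\item[(b)] For every $\beta\in\D\setminus\{\alpha_0(x)\}$, $\cE_{x,\beta}$ has no singular continuous spectrum in $\cD$.
\item[(c)] For every $\lambda\in\partial\D$, the singular part of $\mu_{x,\lambda}$ is carried by a set of Hausdorff dimension zero.
\end{itemize}
\end{Theorem}

\begin{Remark}
(a) By part (c), stationary Verblunsky coefficients almost surely do not produce a singular measure of positive dimension. This covers any number of frequencies and any frequency vector. For non-stationary half-line operators, fractional dimension can occur for all boundary conditions \cite{Zl}.

(b) The exceptional set of $x$ does not depend on $\lambda$ or $\beta$. Nothing of this kind is true at positive exponent. If $L>0$ and the spectrum is the whole circle, then $\mu_{x,\lambda}$ is purely singular continuous for a dense $G_\delta$ set of $\lambda$, by the theorem of Gordon and del Rio--Makarov--Simon \cite[Section 10.3]{S2}.

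(c) Appendix~\ref{app} gives the Schr\"odinger version. For example, the critical almost Mathieu operator is purely singular continuous, but for almost every phase \emph{every} non-zero change of the potential at one site makes it pure point.

(d) Two questions are left open. In Corollary~\ref{dich} we discard a null set of frequencies, because \cite{WD} does. For those frequencies, which include the Liouville ones of \cite[Appendix C]{LDZ}, we only know that a singular continuous part would live on $\{L>0\}$ and have dimension zero. We also do not know whether $\cD=\cZ$ for analytic coefficients with several frequencies.
\end{Remark}

Let us compare this with earlier work. Kotani theory \cite{Ko}, \cite[Section 10.11]{S2} identifies $\cZ$ as an essential support of the absolutely continuous part, but it does not see sets of Lebesgue measure zero. Spectral averaging then removes the singular part on $\cZ$ for Lebesgue almost every boundary condition. Damanik and Lenz \cite[Proposition 2.3]{DL} used the same principle for almost every local perturbation of operators with zero-measure spectrum. Averaging says nothing about a prescribed parameter such as $\lambda=1$. Poltoratski and Remling \cite{PR} excluded singular spectrum at points where the reflectionless set has positive upper density, which gives no information when $\cZ$ is a null set. On $\{L>0\}$, Theorem~\ref{general}(c) is due to Simon \cite{S07}. Levi \cite{Le} constructed a deterministic whole-line operator with a spectral measure of dimension one, all of whose half-line restrictions are zero-dimensional.

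For analytic coefficients, Avila's global theory \cite{Av1} divides $\cZ$ into a subcritical and a critical part. Absolute continuity in the subcritical part is obtained from almost reducibility \cite{Av2,LDZ,YLZ}. That method has the advantage of treating extended matrices and, for Diophantine frequencies, all phases. It does not reach the critical part, which \cite{Av1} avoids by passing to typical potentials. Our proof uses no conjugation of the cocycle and does not distinguish the two parts.

The idea is as follows. Kotani's formula expresses $2L(z)$ as the mean one-step decay of the Weyl solution. Spectral mass created by a boundary at some site forces decay over the following sites, and the total decay is much larger than the mass. If the same spectral parameter is not charged again at nearby sites, these contributions do not overlap. The averaged mass of a small arc is then a small multiple of $L$ near that arc. On $\cD$, $L$ is in turn controlled by the density of states, which is a finite measure. The bookkeeping is an instance of the mass transport principle \cite[Chapter 8]{LP}. To prove $\cD=\cZ$ we combine three known devices: complex phases \cite{Av1}, a length scale of Jitomirskaya--Last type \cite{JL}, and the iteration over regular intervals used in localization proofs \cite{J99}.

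Section~\ref{s2} collects background material. The mass transport bound is proved in Section~\ref{s3} and the identity $\cD=\cZ$ in Section~\ref{s4}. Section~\ref{s5} proves the results stated above, and Appendix~\ref{app} treats Schr\"odinger operators.

\section{Preliminaries}\label{s2}

Throughout, $I_t(\xi)=\{\xi e^{i\theta}:|\theta|<t\}$. For an arc $I=I_t(\xi)$ we write $z_I=e^{-t}\xi$. We use the fact that a finite family of arcs has a subfamily with the same union in which no point is covered more than twice.

\subsection{Schur Functions and Spectral Measures}\label{s21}

The facts in this subsection can be found in \cite[Sections 2.2, 2.7, 3.1, 3.2, 4.4]{S1}. A probability measure $\sigma$ has Schur function $s:\D\to\overline\D$ if
$$
F(z):=\int\frac{\xi+z}{\xi-z}\,d\sigma(\xi)=\frac{1+zs(z)}{1-zs(z)} .
$$
The singular part of $\sigma$ is carried by the set of $\zeta$ at which $zs(z)\to1$ radially.

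Let $f(z,x)$ be the Schur function of $\mu_x$. Then $\mu_{x,\lambda}$ has Schur function $\lambda f(z,x)$, and
\begin{equation}\label{schur}
zf(z,Tx)=m_{\alpha(x)}(f(z,x)),\qquad m_a(u)=\frac{u-a}{1-\bar au}.
\end{equation}
A \emph{solution} at $z$ is a sequence in $\C^2$ with $\psi_{n+1}=A_z(T^nx)\psi_n$. Its \emph{slope} $s_n=\psi_n^2/\psi_n^1\in\widehat\C$ obeys
\begin{equation}\label{slope}
s_{n+1}=m_{\alpha_n}(s_n/z).
\end{equation}
The solution with $\psi_0=(1,\bar\lambda)$ is $z^{-n/2}(\varphi_n,\bar\lambda\varphi_n^*)$, where $\varphi_n$ are the orthonormal polynomials of $\mu_{x,\lambda}$. For $n\ge1$ and $|\tau|=1$, the polynomial $\varphi_n-\tau\varphi_n^*$ has degree $n$, and its zeros are simple and lie on $\partial\D$. Also, $\mu_{x,\lambda}(\{\zeta\})=(\sum_n|\varphi_n(\zeta)|^2)^{-1}$.

For a two-sided sequence, let $f_j$ be the Schur function with parameters $\alpha_j,\alpha_{j+1},\dots$, and $g_j$ the one with parameters $-\bar\alpha_{j-1},-\bar\alpha_{j-2},\dots$. Both $zf_j$ and $1/g_j$ obey \eqref{slope}. The spectral measure of $\delta_j$ for the extended CMV matrix has Schur function $f_jg_j$. This is Khrushchev's formula for $|\varphi_n|^2d\mu$, with the boundary moved to $-\infty$. The spectral measures of $\delta_j$, $j\ge1$, determine the spectral type; in fact two of these vectors suffice \cite[Theorem 10.16.5]{S2}.

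\subsection{The Weyl Solution}

Let $0<r=|z|<1$ and $Q(v)=|v^1|^2-|v^2|^2$. The first factor in \eqref{coc} preserves $Q$, so
\begin{equation}\label{Q}
Q(v)-Q(A_zv)=(1-r)\big(|v^1|^2+r^{-1}|v^2|^2\big)\ge(1-r)\|v\|^2 .
\end{equation}
The \emph{Weyl solution} is the solution $\psi$ with $\psi_0=(1,zf(z,x))$. By \eqref{schur} its slope at $n$ is $zf(z,T^nx)\in r\overline\D$. Hence $J_n=Q(\psi_n)$ is positive, and it decreases by \eqref{Q}. Put
$$
\ell(z,x)=\log\frac{J_0}{J_1}>0,\qquad w(z,x)=\frac{1-r}{J_0}=\frac{1-r}{1-|zf(z,x)|^2}\le1 .
$$
Then $\ell(z,T^nx)=\log(J_n/J_{n+1})$, and \eqref{Q} gives
\begin{equation}\label{decay}
\sum_{n=0}^{K-1}\ell(z,T^nx)=\log\frac{J_0}{J_K}\ \ge\ 1-\frac{J_K}{J_0}\ \ge\ w(z,x)\sum_{n=0}^{K-1}\|\psi_n\|^2 .
\end{equation}
In particular $\ell\ge w$. Since $(1-r^2)\|\psi_n\|^2/2\le J_n\le\|\psi_n\|^2$, the Weyl solution almost surely decays exponentially at rate $\frac12\int\ell\,d\PP$. The Oseledets theorem gives Kotani's formula
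\begin{equation}\label{kotani}
\int\ell(z,x)\,d\PP(x)=2L(z).
\end{equation}
It also shows that, almost surely, every solution that is not a multiple of $\psi$ grows at rate $L(z)$.

Suppose that $\sigma$ has Schur function $f(\cdot,x)g$, where $g$ is any Schur function, possibly a unimodular constant. Then $\Re F\le4/(1-|zf|^2)$. Bounding the Poisson kernel from below on $I$, we obtain, with an absolute constant $C_1$,
\begin{equation}\label{dom}
\sigma(I)\le C_1\,w(z_I,x)\qquad\text{for all arcs }I=I_t(\xi),\ t\le1 .
\end{equation}

\subsection{The Density of States and the Set $\cD$}

Let $k$ be the density of states measure, a probability measure on $\partial\D$. The Thouless formula \cite[Section 10.5]{S2} reads
$$
\gamma(z):=L(z)+\tfrac12\log|z|=\mathrm{const}+\int\log|z-\xi|\,dk(\xi).
$$
Thus $\gamma$ is subharmonic on $\C$ and harmonic on $\D$. It is non-negative on $\D$, by \eqref{kotani} and $J_1\le rJ_0$. Fix $\zeta\in\partial\D$ and write $h(t)=L(e^{-t}\zeta)$. Then
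\begin{equation}\label{h}
h(t)=\mathrm{const}+\frac12\int\log\big(|\zeta-\xi|^2+4\sinh^2(t/2)\big)\,dk(\xi),
\end{equation}
so $h(t)$ decreases to $L(\zeta)$ as $t\downarrow0$. In particular $\cD\subset\cZ$. From $\gamma\ge0$ and Harnack's inequality we get
\begin{equation}\label{harnack}
h(t)\ge t/2,\qquad h(st)\le s\,h(t)\quad(s\ge1).
\end{equation}

\begin{Lemma}\label{setD}
{\rm(a)} If $\zeta\in\cD$, then $\limsup_{t\downarrow0}k(I_t(\zeta))/L(e^{-t}\zeta)>0$.

{\rm(b)} If $\zeta\in\cZ$ and, for some $\epsilon>0$, $k(I_t(\zeta))\le t^\epsilon$ for all small $t$, then $\zeta\in\cD$.

{\rm(c)} The set $\cZ\setminus\cD$ has Hausdorff dimension zero.
\end{Lemma}

\begin{proof}
By \eqref{h}, for $t\le1$,
\begin{equation}\label{dyadic}
h(2t)-h(t)\le C\int\min\Big\{1,\frac{t^2}{|\zeta-\xi|^2}\Big\}\,dk(\xi)\le C\sum_{j\ge0}4^{-j}k(I_{2^jt}(\zeta)).
\end{equation}
(a) Suppose $k(I_s(\zeta))\le\epsilon h(s)$ for $s\le s_0$. By \eqref{harnack}, the right side of \eqref{dyadic} is at most $C\epsilon h(t)+Ct^2/s_0^2$, and $t^2=o(h(t))$. If this is possible for every $\epsilon>0$, then $h(2t)/h(t)\to1$.

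(b) We may take $\epsilon<1$. Then \eqref{dyadic} gives $h(2t)-h(t)=O(t^\epsilon)$. Summing over dyadic scales and using $L(\zeta)=0$, we get $h(t)=O(t^\epsilon)$. This is incompatible with $h(2t)/h(t)\to1$.

(c) Fix $\epsilon>0$. By (b), every point of $\cZ\setminus\cD$ is the center of arbitrarily short arcs with $k(I_t)>t^\epsilon$. By Vitali's covering lemma, the set has finite $\epsilon$-dimensional Hausdorff measure.
\end{proof}

\section{A Mass Transport Bound}\label{s3}

We first show that the decay of the Weyl solution is much larger than the bound in \eqref{dom}.

\begin{Lemma}\label{gain}
For every $x\in\Omega$, $\zeta\in\partial\D$ and $\Lambda>0$ there is $K$ such that
\begin{equation}\label{gaineq}
\sum_{n=0}^{K-1}\ell(z_I,T^nx)\ge\Lambda\,w(z_I,x)
\end{equation}
for all sufficiently short arcs $I\ni\zeta$.
\end{Lemma}

\begin{proof}
As $I$ shrinks, $z=z_I$ tends to $\zeta$ non-tangentially.

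\textbf{Case 1:} no non-zero solution at $\zeta$ is square-summable at $+\infty$. By compactness of the unit sphere there is $K$ with $\sum_{n<K}\|\phi_n\|^2>\Lambda\|\phi_0\|^2$ for all non-zero solutions $\phi$ at $\zeta$. The same then holds at all nearby $z$. Since $\|\psi_0\|\ge1$, \eqref{decay} gives \eqref{gaineq}.

\textbf{Case 2:} there is such a solution $\phi$. On the circle $Q(\phi_n)$ is constant, so it is zero, and we may take $\phi_0=(1,\bar\lambda)$ with $|\lambda|=1$. Then $\|\phi_n\|^2=2|\varphi_n(\zeta)|^2$, and $\mu_{x,\lambda}$ has an atom at $\zeta$ of mass $m=2/\sum_n\|\phi_n\|^2$. Hence $F(z)=(2m+o(1))/(1-z/\zeta)$, and
$$
1-\lambda zf=\frac2{F+1}=\Big(\frac1m+o(1)\Big)(1-z/\zeta).
$$
It follows that $1-|zf|^2=(2/m+o(1))(1-|z|)$. Thus $w(z,x)\to m/2$ and $\psi_0\to\phi_0$. The right side of \eqref{decay} therefore tends to
$$
\sum_{n<K}\|\phi_n\|^2\Big/\sum_{n\ge0}\|\phi_n\|^2,
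$$
which exceeds $1-e^{-\Lambda}$ for large $K$. For short arcs we get $\log(J_0/J_K)>\Lambda\ge\Lambda w$.
\end{proof}

We also need a standard fact about finite measures $\sigma\perp\tau$ on the circle:
\begin{equation}\label{diff}
\text{for $\sigma$-a.e.\ $\zeta$,}\quad \tau(I)<\sigma(I)\quad\text{for all sufficiently short arcs $I\ni\zeta$.}
\end{equation}
To see it, take a $\tau$-null carrier of $\sigma$ and an open set $O$ containing it with $\tau(O)<\epsilon$. A compact set of points of the carrier that violate \eqref{diff} is covered, with overlap at most two, by arcs $I\subset O$ with $\sigma(I)\le\tau(I)$. Its $\sigma$-measure is therefore at most $2\epsilon$.

\begin{Proposition}\label{transport}
Let $\{\sigma_x\}_{x\in\Omega}$ be a measurable family of measures on $\partial\D$ of mass at most one, and let $j\in\Z$. Assume that for almost every $x$:
\begin{itemize}
\item[(i)] $\sigma_x(I)\le C_1w(z_I,T^jx)$ for all arcs $I=I_t(\xi)$ with $t\le1$;
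\item[(ii)] $\sigma_x\perp\sigma_{T^nx}$ for all $n\ge1$.
\end{itemize}
Then $\sigma_x(\cD)=0$ for almost every $x$.
\end{Proposition}

\begin{proof}
Replacing $\sigma_x$ by $\sigma_{T^{-j}x}$, we may assume $j=0$. By invariance of $\PP$, (ii) holds for all $n\ne0$. Let $\nu=d\PP(x)\,d\sigma_x(\zeta)$. We use only arcs from a fixed countable dense family, so that all the sets below are measurable.

Let $\cD_c$ be the set of points lying in arbitrarily short arcs with
\begin{equation}\label{heavy}
k(I)>c\,L(z_I).
\end{equation}
This condition persists under small changes of the open arc $I$. So Lemma~\ref{setD}(a) gives $\cD\subset\bigcup_{c>0}\cD_c$, and it suffices to show $\nu(\Omega\times\cD_c)=0$.

Fix $\Lambda,\epsilon>0$. Given $K$ and an arc $I$, let $E_I$ be the set of $x$ for which \eqref{gaineq} holds and
$$
\sigma_x(I)>\sigma_{T^nx}(I)\qquad\text{for }0<|n|<K.
$$
The points $x$ and $T^nx$ cannot both lie in $E_I$ if $0<n<K$. Hence the sets $T^nE_I$, $0\le n<K$, are pairwise disjoint. By (i), \eqref{gaineq} and \eqref{kotani},
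\begin{equation}\label{mt}
\int_{E_I}\sigma_x(I)\,d\PP\le\frac{C_1}\Lambda\sum_{n=0}^{K-1}\int_{T^nE_I}\ell(z_I,x)\,d\PP\le\frac{2C_1}\Lambda L(z_I).
\end{equation}

The left side of \eqref{gaineq} increases with $K$. By Lemma~\ref{gain}, we can choose one $K$ that works for all $(x,\zeta)$ outside a set of $\nu$-measure less than $\epsilon$. By (ii) and \eqref{diff}, we can then choose $\delta\in(0,1)$ so that the set
$$
S=\{(x,\zeta):\ x\in E_I\text{ for all arcs }I\ni\zeta\text{ of length at most }\delta\}
$$
has a complement of $\nu$-measure less than $2\epsilon$.

Let $B\subset\cD_c$ be compact. Cover $B$ by finitely many arcs $I$ of length at most $\delta$ that satisfy \eqref{heavy} and have overlap at most two. Summing \eqref{mt} over these arcs gives
$$
\nu\big(S\cap(\Omega\times B)\big)\le\frac{2C_1}\Lambda\sum_IL(z_I)\le\frac{2C_1}{c\Lambda}\sum_Ik(I)\le\frac{4C_1}{c\Lambda}.
$$
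Therefore $\nu(\Omega\times\cD_c)\le2\epsilon+4C_1/(c\Lambda)$. Now let $\epsilon\to0$ and $\Lambda\to\infty$.
\end{proof}

\begin{Corollary}\label{returns}
Let $\sigma_x$ be as above and satisfy {\rm(i)}. Suppose that $\sigma_x$ is carried by a set $C_x$, with $\{(x,\zeta):\zeta\in C_x\}$ measurable, and put
$$
N(x,\zeta)=\#\{n\ge1:\zeta\in C_{T^nx}\}.
$$
Then $\sigma_x(\cD\cap\{N(x,\cdot)<\infty\})=0$ for almost every $x$.
\end{Corollary}

\begin{proof}
Fix $m\ge0$. If $N(x,\zeta)=m$ and $\zeta\in C_{T^nx}$ with $n\ge1$, then $N(T^nx,\zeta)<m$. So the restrictions of $\sigma_x$ to $C_x\cap\{N(x,\cdot)=m\}$ satisfy (ii).
\end{proof}

\section{A Doubling Estimate for the Lyapunov Exponent}\label{s4}

In this section $\alpha:\T\to\D$ is real-analytic and $Tx=x+\omega$ with $\omega$ irrational.

\begin{Theorem}\label{doubling}
In this setting $\cD=\cZ$.
\end{Theorem}

Fix $\zeta\in\cZ$. The letters $c,C$ denote positive constants that depend only on $\alpha$. The map $x\mapsto A_z(x)$ extends holomorphically, with determinant one, to a neighborhood of a strip $|\Im x|\le y_0$. Let $L(z,y)$ be the Lyapunov exponent of $A_z(\cdot+iy)$. By subharmonicity it is convex in $y$, and it is bounded for $e^{-1}\le|z|\le1$. For such $z$ we therefore have
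\begin{equation}\label{lip}
|L(z,y)-L(z)|\le C|y|\qquad(|y|\le y_0/2).
\end{equation}

For real or complex $x$, let $A_{j,i}(x)$ be the transfer matrix at $\zeta$ from site $i$ to site $j$. For finite sets $X,Y\subset\Z$ put
$$
\Gamma_x(X,Y)^2=\sum_{i\in X,\,j\in Y}\|A_{j,i}(x)\|_{\rm HS}^2,\qquad\Gamma_x(X)=\Gamma_x(X,X),\qquad\|\phi\|_X^2=\sum_{i\in X}\|\phi_i\|^2 .
$$
Every solution $\phi$ at $\zeta$ satisfies
\begin{equation}\label{cramer}
\Gamma_x(Y)\,\|\phi\|_X\le2\,\Gamma_x(X,Y)\,\|\phi\|_Y .
\end{equation}
Indeed, the two components of $\phi_i$ are linear functionals $e_i^1,e_i^2$ on the two-dimensional space of solutions. Up to sign, the entries of $A_{j,i}$ are the determinants $e_i^a\wedge e_j^b$. Apply Cramer's identity
$$
(e'\wedge e'')\,e=(e\wedge e'')\,e'-(e\wedge e')\,e''
$$
to $\phi$, and take the $\ell^2$-norm over $e$ with site in $X$ and $e',e''$ with sites in $Y$.

Let $M_n=\max_{x\in\T}\Gamma_x([0,n))$, so that $M_n\ge n$. On the strip we have $\Gamma_x([0,n))\le e^{Cn}$. The three lines theorem gives
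\begin{equation}\label{bern}
\Gamma_{x+iy}([0,n))\le M_ne^{Cn|y|}\qquad(x\in\T,\ |y|\le y_0).
\end{equation}

From now on $q$ is a large denominator of a continued fraction convergent of $\omega$. The points $j\omega$, $0\le j<q$, meet every interval of length $4/q$ in $\T$, and their mutual distances exceed $1/(2q)$.

\begin{Lemma}\label{spread}
Let $n\le6q$.

{\rm(a)} There is $y$ with $|y|\le1/q$ such that $\Gamma_{x+iy}([0,n+q))\ge cM_n$ for all $x\in\T$.

{\rm(b)} We have $\Gamma_x([0,n+q))\ge M_n/2$ for a set of $x\in\T$ of measure at least $c$.
\end{Lemma}

\begin{proof}
Let $V(x)=(A_{j,i}(x))_{0\le i,j<n}$, viewed as a vector in a Hilbert space. Choose $x_*\in\T$ with $\|V(x_*)\|=M_n$. The function
$$
G(u)=M_n^{-2}\langle V(x_*),V(x_*+u/q)\rangle
$$
is holomorphic for $|u|<4$, with $G(0)=1$. By \eqref{bern}, $|G|\le C$. Also $\|V(x_*+u/q)\|\ge|G(u)|M_n$.

There is $v\in[-1,1]$ such that $|G|\ge c$ on $[-2,2]+iv$. If no uniform $c$ existed, Montel's theorem would give a limit function with $G(0)=1$ and a zero on each of these segments, which is impossible. Put $y=v/q$. Given $x$, choose $0\le j<q$ with $x+j\omega$ within $2/q$ of $x_*$. Then
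$$
\Gamma_{x+iy}([0,n+q))\ge\Gamma_{x+iy}([j,j+n))=\|V(x+j\omega+iy)\|\ge cM_n .
$$
This proves (a). By Cauchy's estimate, $|G|\ge1/2$ on $[-c_1,c_1]$ for some constant $c_1\in(0,1/4)$. The $q$ intervals $x_*-j\omega+[-c_1/q,c_1/q]$ are disjoint, and the inequality in (b) holds on each of them.
\end{proof}

The next lemma is where $L(\zeta)=0$ is used.

\begin{Lemma}\label{Mdouble}
We have $M_{6q}\le CM_{4q}$.
\end{Lemma}

\begin{proof}
Take $y$ from Lemma~\ref{spread}(a) with $n=6q$. Let $X=[3q,4q)$ and $Y=[0,7q)$. For all $x\in\T$ we have $\Gamma_{x+iy}(Y)\ge cM_{6q}$. Since $X\times Y\subset[0,4q)^2\cup[3q,7q)^2$, \eqref{bern} gives $\Gamma_{x+iy}(X,Y)\le CM_{4q}$.

Let $\phi\neq0$ be a solution at phase $x+iy$, and put $b_m=\|\phi\|_{[mq,(m+1)q)}$. Applying \eqref{cramer} to the translates of $X$ and $Y$, we find
$$
b_m\le\theta\max_{|m'-m|\le3}b_{m'}\quad(m\in\Z),\qquad\theta=CM_{4q}/M_{6q}.
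$$
By iteration, $\max_{|m|\le3p}b_m\ge\theta^{-p}b_0$ for all $p\ge1$. For almost every $x$, solutions grow in both directions at rate at most $L(\zeta,y)$, and $L(\zeta,y)\le C/q$ by \eqref{lip}. Hence $\theta\ge e^{-3C}$.
\end{proof}

Write $M=M_{4q}$. We now estimate $L$ at distance about $1/M$ from $\zeta$.

\begin{Lemma}\label{upper}
There is a constant $\epsilon_0\in(0,1)$, depending only on $\alpha$, such that $L(e^{-\epsilon_0/M}\zeta)\le C/q$.
\end{Lemma}

\begin{proof}
Take $y$ from Lemma~\ref{spread}(a) with $n=4q$. Let $Y=[0,5q)$ and $X=[0,6q)$. At every phase $x+iy$ we have $\Gamma(Y)\ge cM$. By \eqref{bern} and Lemma~\ref{Mdouble}, we also have $\Gamma(X)\le CM$.

Let $t=\epsilon_0/M$ and $z=e^{-t}\zeta$. Then $A_z=A_\zeta D$, with $D=\operatorname{diag}(e^{-t/2},e^{t/2})$ and $\|D-1\|\le t$. Let $\chi$ be a solution at $z$, and $\phi$ the solution at $\zeta$ with $\phi_0=\chi_0$. Variation of constants gives
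$$
\chi_j-\phi_j=\sum_{0\le i<j}A_{j,i}(D-1)\chi_i .
$$
So for $W=X$ and $W=Y$ we have $\|\chi-\phi\|_W\le t\,\Gamma(W)\|\chi\|_W\le\frac12\|\chi\|_W$, provided $\epsilon_0$ is small. With \eqref{cramer},
$$
\|\chi\|_{[q,6q)}\le2\|\phi\|_X\le C\|\phi\|_Y\le C\|\chi\|_{[0,5q)} .
$$
This holds for all $x\in\T$ and all solutions, so it can be iterated. We get $L(z,y)\le C/q$, and \eqref{lip} finishes the proof.
\end{proof}

\begin{Lemma}\label{lower}
For $0<t\le1$ we have $L(e^{-t}\zeta)\ge\dfrac cq\log\dfrac{tM}{12}$.
\end{Lemma}

\begin{proof}
Let $x$ be real, $r=e^{-t}$ and $z=r\zeta$. Denote the transfer matrices at $z$ by $A^z_{j,i}$, and let $i\le j$. We work in the orthonormal basis $(1,\pm1)/\sqrt2$.

For $m=j-i\ge1$, each entry of $A_{j,i}^z$ in this basis has the form $\frac12z^{-m/2}(\varphi_m\pm\varphi_m^*)$. The polynomial here has degree $m$ and all its zeros $\xi$ lie on the circle. Since $|r\zeta-\xi|^2\ge r|\zeta-\xi|^2$, it follows that
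$$
\|A_{j,i}\|_{\rm HS}\le\|A^z_{j,i}\|_{\rm HS}.
$$

Let $\psi$ be the Weyl solution at $z$, and let $\phi$ be the solution at $z$ for which $\phi_i$ is one of the two basis vectors. Then $Q(\phi_i)=0$, so $Q(\phi_j)\le0$ by \eqref{Q}. The determinant of two solutions is constant. Hence
$$
\|\psi_i\|\ge|\det(\phi_j,\psi_j)|\ge|\phi_j^2|\big(|\psi_j^1|-|\psi_j^2|\big)\ge\frac{\|\phi_j\|\,J_j}{2\|\psi_j\|}.
$$
Thus $\|A^z_{j,i}\|_{\rm HS}\le3\|\psi_i\|\|\psi_j\|/J_j$. A matrix of determinant one and its inverse have the same Hilbert--Schmidt norm. Summing over $i,j\in[0,n)$ and using \eqref{Q}, we get
$$
\Gamma_x([0,n))\le\frac{3\|\psi\|^2_{[0,n)}}{J_n}\le\frac{3J_0}{(1-r)J_n}.
$$
Take $n=5q$. By Lemma~\ref{spread}(b) and $1-r\ge t/2$, we have $J_0/J_{5q}\ge tM/12$ on a set of measure at least $c$. Everywhere we have $J_0/J_{5q}\ge1$. Finally, $\int\log(J_0/J_{5q})\,dx=10qL(z)$ by \eqref{kotani}.
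\end{proof}

\begin{proof}[Proof of Theorem~\ref{doubling}]
Let $h(t)=L(e^{-t}\zeta)$. By Lemmas~\ref{upper} and \ref{lower}, there is a constant $B$ such that $h(B/M)\ge2h(\epsilon_0/M)$ for all large $q$. Since $M\ge4q\to\infty$ and $h$ is monotone, $h(2t)/h(t)$ cannot tend to $1$. Hence $\zeta\in\cD$.
\end{proof}

\section{Proof of the Main Theorems}\label{s5}

The Lebesgue decomposition of a measure depends measurably on the measure. Hence the sets of pairs $(x,\lambda)$ and $(x,\beta)$ at which Theorem~\ref{general}(a) and (b) fail are measurable. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, it suffices to prove these two statements when $\lambda=\lambda(x)$ and $\beta=\beta(x)\ne\alpha(x)$ are arbitrary measurable functions of $x$.

\subsection{All Boundary Conditions}\label{s51}

We prove Theorem~\ref{general}(a). Let $\sigma_x$ be the singular continuous part of $\mu_{x,\lambda(x)}$. By \eqref{dom} it satisfies (i) with $j=0$. It is carried by
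$$
C_x=\Big\{\zeta:\ \lim_{r\uparrow1}r\zeta f(r\zeta,x)=\overline{\lambda(x)}\Big\}.
$$
Let $\zeta\in C_x\cap C_{T^nx}$ with $n\ge1$. Pass to the limit in \eqref{slope}. The solution at $\zeta$ with slope $\overline{\lambda(x)}$ at $0$ then has slope $\overline{\lambda(T^nx)}$ at $n$, that is,
\begin{equation}\label{para}
\varphi_n(\zeta)=\lambda(T^nx)\overline{\lambda(x)}\,\varphi_n^*(\zeta).
\end{equation}
This equation has $n$ solutions. So $N(x,\cdot)=0$ on $C_x$ outside a countable set. Since $\sigma_x$ is continuous, Corollary~\ref{returns} gives $\sigma_x(\cD)=0$ almost surely. \qed

\subsection{Changing One Coefficient}

The following lemma takes the place of \eqref{para}.

\begin{Lemma}\label{three}
Let $0<n<n'$, let $\alpha_0,\dots,\alpha_{n'}\in\D$, and let $\beta_i\in\D\setminus\{\alpha_i\}$ for $i\in\{0,n,n'\}$. Then there are only finitely many $z\ne0$ for which the system
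\begin{gather}
za_{i+1}=m_{\alpha_i}(a_i),\qquad zb_{i+1}=m_{\alpha_i}(b_i)\qquad(0\le i<n'),\label{rec}\\
m_{\alpha_i}(a_i)=m_{\beta_i}(b_i)\qquad(i=0,n,n')\label{match}
\end{gather}
has a solution with all $a_i,b_i\in\widehat\C$.
\end{Lemma}

\begin{proof}
Equation \eqref{match} with $i=0$ determines $b_0$ from $a_0$. Each of the other two equations then says that $a_0$ is a root of a binary quadratic form whose coefficients are polynomials in $z$. So the system is solvable exactly where a resultant, which is a polynomial in $z$, vanishes.

Suppose that it vanishes identically. Choose solutions along a sequence $z\to0$ for which all $a_i$ and $b_i$ converge in $\widehat\C$. By \eqref{rec}, if $a_{i+1}$ has a finite limit, then $a_i\to\alpha_i$. The same holds for $b$.

Since $m_a(\infty)=-1/\bar a$, equation \eqref{match} at $n'$ prevents $a_{n'}$ and $b_{n'}$ from both tending to $\infty$. Hence one of $a_n,b_n$ tends to $\alpha_n$. By \eqref{match} at $n$, the other also has its limit in $\D$. Therefore both $a_0$ and $b_0$ tend to $\alpha_0$. Now \eqref{match} at $0$ gives $m_{\beta_0}(\alpha_0)=0$, which contradicts $\beta_0\ne\alpha_0$.
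\end{proof}

We prove Theorem~\ref{general}(b). Fix $j\ge1$. Let $\sigma_x$ be the singular continuous part of the spectral measure of $\delta_j$ for $\cE_{x,\beta(x)}$. That spectral measure has Schur function $f(\cdot,T^jx)\tilde g_j$, where $\tilde g_j$ is the left Schur function of the modified sequence. So (i) holds by \eqref{dom}. Moreover, $\sigma_x$ is carried by the set $C_x$ of points at which $zf(z,T^jx)\tilde g_j(z)\to1$ radially.

Let $\zeta\in C_x\cap C_{T^nx}\cap C_{T^{n'}x}$ with $0<n<n'$. Let $f_i,g_i$ be the Schur functions of the unmodified sequence $\{\alpha_i(x)\}$. Choose $r\uparrow1$ along a sequence so that, with $z=r\zeta$, the limits
$$
a_i=\lim f_i(z),\qquad b_i=\lim\frac1{zg_i(z)}\qquad(0\le i\le n')
$$
exist in $\widehat\C$. They satisfy \eqref{rec} at $\zeta$.

Since $\zeta\in C_x$, the slopes $zf_j$ and $1/\tilde g_j$ have the same limit. Between sites $1$ and $j$ they obey the same invertible recursion \eqref{slope}. So their limits at site $1$ agree as well, which says that $m_{\alpha_0}(a_0)=m_{\beta(x)}(b_0)$. In the same way, \eqref{match} holds at $n$ and $n'$, with $\beta_i=\beta(T^ix)$.

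By Lemma~\ref{three}, $N(x,\cdot)\le1$ on $C_x$ outside a countable set. Corollary~\ref{returns} gives $\sigma_x(\cD)=0$ almost surely. As $j\ge1$ was arbitrary, the proof is complete. \qed

\subsection{The Dimension of the Singular Part}

We prove Theorem~\ref{general}(c). Atoms form a countable set. The set $\cZ$ is covered by part (a) and Lemma~\ref{setD}(c). For $\{L>0\}$ we repeat the argument of \cite{S07}, to make clear that the exceptional set of $x$ does not depend on $\lambda$.

Let $v_n=\frac1n\log\|(\varphi_n,\varphi_n^*)\|$, formed with the polynomials of $\mu_{x,\lambda}$. For almost every $x$, these subharmonic functions are locally uniformly bounded above on $\C$. For $z\in\D$, the vector $(1,\bar\lambda)$ is never a multiple of $(1,zf)$. By the statement after \eqref{kotani} and Fubini's theorem, for almost every $x$ and all $\lambda$ we have $v_n\to\gamma$ almost everywhere in $\D$. Both $v_n$ and $\gamma$ satisfy $v(1/\bar z)=v(z)-\log|z|$, so the convergence holds almost everywhere in $\C$.

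By the Brelot--Cartan theorem \cite[Section 3.4]{Ra}, $\limsup v_n$ agrees with a subharmonic function outside a polar set. That function equals $\gamma$ almost everywhere, hence everywhere. On the other hand, $\sum n^{-2}|\varphi_n(\zeta)|^2<\infty$ for $\mu_{x,\lambda}$-almost every $\zeta$, and at such points $\limsup v_n\le0$. Thus the restriction of $\mu_{x,\lambda}$ to $\{L>0\}$ is carried by a polar set. Polar sets have Hausdorff dimension zero. \qed

\subsection{Analytic Quasi-Periodic Coefficients}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts (b) and (c) follow from Theorems~\ref{general} and \ref{doubling}. For (a), it remains to exclude atoms of $\mu_x$ in $\cZ$.

Apply Corollary~\ref{returns} to the point part of $\mu_x$, with $C_x$ as in Section~\ref{s51} and $\lambda\equiv1$. For almost every $x$, each atom $\zeta\in\cZ$ has $N(x,\zeta)=\infty$. By \eqref{para}, it is a zero of $\varphi_n-\varphi_n^*$ for some $n\ge1$. These zeros are simple, and the coefficients are real-analytic in $x$. So they lie on countably many real-analytic branches $\zeta(x)$, each defined on an interval.

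If (a) fails, there are a branch and a set $U$ of positive measure such that $\zeta(x)\in\cZ$ and $\mu_x(\{\zeta(x)\})>0$ for $x\in U$. We distinguish two cases.

\textbf{Case 1:} the branch is not constant. After shrinking $U$, it is injective on $U$. Let $\sigma_x$ be the restriction of $\mu_x$ to $\{\zeta(x)\}$ for $x\in U$, and let $\sigma_x=0$ otherwise. Since $x+n\omega\ne x$ for $n\geq1$, this family satisfies (i) and (ii). This contradicts Proposition~\ref{transport}.

\textbf{Case 2:} $\zeta(x)\equiv\zeta_0\in\cZ$. By \eqref{dom}, $w\le\ell$ and \eqref{kotani},
$$
\int\mu_x(\{\zeta_0\})\,dx\le2C_1L(e^{-t}\zeta_0)\to0\qquad(t\downarrow0),
$$
which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dich}]
We use \cite[Theorem 1.2]{WD}, which states the following. Suppose that $L\ge\delta>0$ for all frequencies in a compact interval $\mathcal I$ and all $\zeta$ in a compact arc $\mathcal K$. Then for every $x$ and almost every $\omega\in\mathcal I$, the measure $\mu_x$ is pure point on $\mathcal K$.

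The exponent is jointly continuous in $(\omega,\zeta)$ at every point with $\omega$ irrational \cite{AJS}. So countably many such rectangles $\mathcal I\times\mathcal K$ cover all pairs with $\omega$ irrational and $L>0$. By Fubini's theorem, $\mu_x$ is pure point on $\partial\D\setminus\cZ$ for almost every $(\omega,x)$. Theorem~\ref{main}(a) gives the rest.
\end{proof}

\appendix

\section{Schr\"odinger Operators}\label{app}

Let $v:\Omega\to\R$ be bounded and measurable, let $v_n=v(T^nx)$, and let
$$
(H_xu)(n)=u(n+1)+u(n-1)+v_nu(n).
$$
Let $H_x^+$ be the restriction to $n\ge0$, and $P_0$ the projection onto $\delta_0$. Define $\cZ,\cD\subset\R$ as before, with $L(E+it)$ in place of $L(e^{-t}\zeta)$.

\begin{Theorem}\label{schr}
For almost every $x$, the operators $H_x^++\beta P_0$, $\beta\in\R$, and $H_x+\beta P_0$, $\beta\in\R\setminus\{0\}$, have no singular continuous spectrum in $\cD$. If $T$ is an irrational rotation of $\T$ and $v$ is real-analytic, then $\cD=\cZ$.
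\end{Theorem}

\begin{proof}
We list the replacements for the formulas used above. Arcs become intervals $I=(E-t,E+t)$, with $z_I=E+it$. The function
$$
L(E+it)=\frac12\int\log((E-s)^2+t^2)\,dk(s)
$$
is positive and harmonic in the upper half-plane. So \eqref{harnack} holds for $t\le1$ with $c(E)t$ in place of $t/2$, and Lemma~\ref{setD} follows as before.

\emph{The transport bound.} For $z=E+it$, let $\psi$ be the solution that is square-summable at $+\infty$, with $\psi(0)=1$. Put
$$
m(z,x)=-\psi(1),\qquad J_n=\sum_{i\ge n}|\psi(i)|^2,\qquad\ell=\log\frac{J_0}{J_1},\qquad w=\frac1{J_0}.
$$
Then $\Im m=tJ_1$, and \eqref{decay} holds. Formula \eqref{kotani} is in \cite{S83}. For either operator and $j\ge0$, the diagonal Green function has the form $G(j,j)=(b-z-m(z,T^jx)-m_-)^{-1}$, with $b$ real and $\Im m_-\ge0$. Hence $t\Im G(j,j)\le w(z,T^jx)$, which gives (i).

Case 1 of Lemma~\ref{gain} is unchanged. In Case 2, the square-summable solution $\phi$ is an eigenvector of a half-line operator $H'$. This operator acts on $n\ge0$ with a suitable boundary condition if $\phi(0)\ne0$, and on $n\ge1$ otherwise. The operators $(E-z)(H'-z)^{-1}$ converge strongly to the eigenprojection as $z\to E$ non-tangentially. Therefore
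$$
\frac{J_K}{J_0}\to\sum_{n\ge K}|\phi(n)|^2\Big/\sum_{n\ge0}|\phi(n)|^2,
$$
which is small for large $K$. Proposition~\ref{transport} and Corollary~\ref{returns} follow.

\emph{Counting returns.} Choose $\beta(x)$ measurably, and write $\beta_i=\beta(T^ix)$. Let $C_x$ be the set where $|G(j,j)|\to\infty$ as $t\downarrow0$. On the half-line take $j=0$. Then \eqref{para} becomes $\phi(n-1)=\beta_n\phi(n)$, where $\phi$ is the solution with $\phi(0)=1$ and $\phi(1)=E-v_0-\beta_0$. This is a non-trivial polynomial equation in $E$.

On the line take $j=0,1$. Let $a_i$ and $b_i$ be the ratios $u(i+1)/u(i)$ for the right and left Weyl solutions $u$ of $H_x$. The system of Lemma~\ref{three} becomes
$$
\frac1{a_i}=z-v_{i+1}-a_{i+1},\quad\frac1{b_i}=z-v_{i+1}-b_{i+1},\qquad a_i=b_i-\beta_i\ \ (i=0,n,n').
$$
Suppose it is solvable for all $z$, and let $z\to\infty$. If $a_{i+1}$ stays bounded, then $a_i\to0$, and likewise for $b$. The condition at $n'$ reads $1/a_{n'-1}=1/b_{n'-1}+\beta_{n'}$. So along a subsequence one of $a_{n'-1},b_{n'-1}$ stays bounded. Then one of $a_n,b_n$ stays bounded, and hence both do. This gives $a_0,b_0\to0$, which contradicts $\beta_0\ne0$. The first statement of the theorem now follows as in Section~\ref{s5}.

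\emph{The doubling estimate.} Use the functionals $e_i(\phi)=\phi(i)$, and put $\Gamma_x(X,Y)^2=\sum|p_{i,j}(E)|^2$ with $p_{i,j}=e_i\wedge e_j$. For $i<j$ and real $x$, $\pm p_{i,j}$ is a Dirichlet determinant, so its zeros are real. We have $M_n\ge\sqrt n$ for $n\ge2$. Inequality \eqref{cramer} and Lemmas~\ref{spread} and \ref{Mdouble} are unchanged. In Lemma~\ref{upper}, let $\chi$ and $\phi$ agree at $0$ and $1$, and use
$$
\chi(j)-\phi(j)=\pm(z-E)\sum_{0<i<j}p_{i,j}(E)\chi(i).
$$
In Lemma~\ref{lower}, let $\phi$ be the solution at $z$ with $\phi(i)=0$ and $\phi(i+1)=1$. For $j>i$,
$$
\Im\frac{\phi(j+1)}{\phi(j)}\ge0,\qquad\Im\frac{\psi(j+1)}{\psi(j)}=-\frac{tJ_{j+1}}{|\psi(j)|^2}.
$$
The Wronskian of $\phi$ and $\psi$ has modulus $|\psi(i)|$. Hence
$$
|p_{i,j}(E)|\le|p_{i,j}(z)|=|\phi(j)|\le\frac{|\psi(i)||\psi(j)|}{tJ_{j+1}},
$$
and so $t\,\Gamma_x([0,n))\le J_0/J_n$. The proof of Theorem~\ref{doubling} now applies.
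\end{proof}

\begin{Corollary}
Let $v(x)=2\cos2\pi x$ and let $\omega$ be irrational. For almost every $x$, the operator $H_x+\beta P_0$ has pure point spectrum for every $\beta\ne0$.
\end{Corollary}

\begin{proof}
The essential spectrum has Lebesgue measure zero \cite{La,AK}, and $L$ vanishes on it \cite{BJ}. Apply Theorem~\ref{schr}.
\end{proof}

\begin{Remark}
This example shows that both restrictions in Theorem~\ref{schr} are needed. For $\beta=0$, the operator $H_x$ is purely singular continuous for every $x$ \cite{J21}. For $x=0$ the potential is even, and the odd part of $H_0$ is unitarily equivalent to $H^+_\omega$. So this half-line operator is purely singular continuous, and the exceptional set of phases is not empty.
\end{Remark}

\end{document}
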